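\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\E{\mathbb E}\def\P{\mathbb P}\def\eps{\varepsilon}
\def\CC{\mathcal C}\def\CF{\mathcal F}\def\CD{\mathcal D}\def\CB{\mathcal B}
\def\CI{\mathcal I}\def\CO{\mathcal O}\def\CX{\mathcal X}\def\CZ{\mathcal Z}
\def\cA{\mathscr A}\def\bu{\mathbf u}\def\bD{\mathbf D}\def\bc{\mathbf c}
\def\sn{\slashed{\nabla}}\def\rp{\mathrm p}\def\re{\mathrm e}
\def\sB{\mathsf B}\def\sV{\mathsf V}\def\sH{\mathsf H}\def\sT{\mathsf T}
\def\sQ{\mathsf Q}\def\sF{\mathsf F}\def\sm{\mathsf m}\def\pc{\mathsf c}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dg}{dg}

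\begin{document}
\title{The Dynamical Higgs--Yukawa$_2$ Model:\\ Global Solutions on the Plane and Correlation Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Langevin dynamic of the Yukawa$_2$ theory with a quartic boson self-interaction is well-posed globally in time and space, at all couplings, in the extended CAR algebra of Chandra, Hairer and Peev. The fermionic noise needs no smoothing and may be as rough as its Wick square permits. On the torus we also show that all space-time correlation functions of the Galerkin approximations converge, and that the Euclidean Higgs--Yukawa$_2$ state is stationary for the limit.
\end{abstract}

\tableofcontents

\section{Introduction}

Stochastic quantisation \cite{PW} seeks to realise a Euclidean field theory as the stationary state of a Langevin equation. One has to renormalise the equation and solve it locally, then rule out explosion, and finally take expectations and identify the stationary state. For the bosonic $\Phi^4_2$ theory all three steps are understood, see \cite{JLM,DPD,MW}. This article deals with the last two steps when the $\Phi^4_2$ field is coupled to a Dirac fermion.

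\subsection{Singular Equations with Fermions}

Euclidean fermions can be realised as anticommuting elements of a CAR algebra $\mathcal A$ with its vacuum state $\omega$ \cite{OS}. On this basis \cite{ABDG} developed a Grassmann stochastic calculus and quantised the Yukawa$_2$ model with a fixed ultraviolet cut-off. There the boson is Gaussian and is integrated out, which a $\phi^4$ term does not allow. Cut-offs were removed for purely fermionic models by a flow equation in \cite{DFG}. Weak solutions of a singular fermionic equation were obtained in \cite{DFGG} from a Girsanov formula.

Renormalised products of fermions are unbounded operators. Chandra, Hairer and Peev \cite{CHP} therefore replaced $\mathcal A$ by a projective limit $\cA$ of $C^*$-algebras $\cA_n$. Their main result \cite[Theorem~1.4]{CHP} solves the Higgs--Yukawa$_2$ dynamic on the torus in each $\cA_n$, up to a random time $T_n$, for a fermionic noise smoothed by $\delta>0$ derivatives. They later reached the physical value $\delta=0$, again locally in time \cite[Theorem~1.6]{CHP2}. These are the closest earlier results. They do not exclude $\inf_nT_n=0$, so they give no solution in $\cA$ itself. Since the vacuum state is only densely defined on $\cA$, they give no correlation functions either.

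\subsection{Overview of Main Results}

Fix $m,M,\lambda>0$ and $g\in\R$, none of which is assumed small. On $\Lambda=\T^2=(\R/\Z)^2$ or $\Lambda=\R^2$, the action is
\[
\mathcal S=\int_\Lambda\Big(\frac12|\nabla\phi|^2+\frac{m^2}2\phi^2+\frac\lambda4\phi^4+\bar u\cdot(M-\sn+g\phi)u\Big),\qquad
\sn=\begin{pmatrix}0&-\partial_1+i\partial_2\\-\partial_1-i\partial_2&0\end{pmatrix}.
\]
Let $D=M+\sn$, with adjoint $D^*=M-\sn$ and transpose $D^T$, and set
\[
\bD=D\oplus D^T,\quad A=DD^*=M^2-\Delta,\quad A_B=m^2-\Delta,\quad L=\partial_t+A,\quad L_B=\partial_t+A_B .
\]
As in \cite{CHP}, the fermionic unknown is $\Upsilon=(\upsilon,\bar\upsilon)$, and $\bu=(u,\bar u)=\bD\Upsilon$. We write $q(\bu,\bu')=\bu_3\bu'_1+\bu_4\bu'_2$, so that $q(\bu,\bu)=\bar u\cdot u$. The dynamic is driven by a space-time white noise $\xi$ and a Grassmann Gaussian noise $\Psi=(\psi,\bar\psi)$ with
\[
\omega\big(\psi(f)\bar\psi(f')\big)=\int_{\R\times\Lambda}f\cdot A^{-\delta}\mathcal Qf',\qquad \mathcal Q\in\{\pm D^{-1},\pm(D^*)^{-1}\}.
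\]
The choice in \cite[Section~3]{CHP} is $\mathcal Q=-(D^*)^{-1}$. For stationarity we use $\mathcal Q=D^{-1}$, which has the same principal symbol. The regularised equation is
\begin{equation}\label{eq:main}
\begin{aligned}
L_B\phi&=-J'\big[\lambda(\phi^3-3c^1\phi)+g\big(q(\bu,\bu)-c^2-c^3\phi\big)\big]+\xi_\eps,&\phi(0)&=J'\phi_0,\\
L\Upsilon&=-gJ(\phi\,\bu)+\Psi_\eps,&\Upsilon(0)&=J\Upsilon_0 .
\end{aligned}
\end{equation}
We allow two regularisations.
\begin{itemize}
\item \emph{Mollification}, as in \cite{CHP}. The noises are convolved with a real mollifier at parabolic scale $\eps$, and $J=J'=1$.
\item \emph{Galerkin approximation} on $\T^2$. Let $P_N$ be the projection onto frequencies $|p|\le N$, where $|\cdot|$ is the maximum norm on $\Z^2$. Then $\eps=1/N$, $J=P_N$, $J'=P_{2N}$, $\xi_\eps=J'\xi$ and $\Psi_\eps=J\Psi$.
\end{itemize}
Consider the stationary fields $Z^0=L_B^{-1}\xi_\eps$, $\Upsilon^0=L^{-1}\Psi_\eps$, $\bu^0=\bD\Upsilon^0$ and $\bu^1=-g\bD L^{-1}\bu^0$. The counterterms, whose dependence on $\eps$ we suppress, are
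\begin{equation}\label{eq:ct}
c^1=\E\,(Z^0)^2,\qquad c^2=\omega\big(q(\bu^0,\bu^0)\big),\qquad c^3=\omega\big(q(\bu^0,\bu^1)+q(\bu^1,\bu^0)\big).
\end{equation}
For $\delta>0$ the constant $c^3$ converges. Everything below then also holds with $c^3$ replaced by $0$, which is the equation of \cite{CHP}.

\subsubsection{Global Solutions}

To pose \eqref{eq:main} in $\cA$, the constants $c^2,c^3$ are lifted to central elements. Section~\ref{sec:alg} specifies the lift and defines admissible initial data. These are Grassmann-valued data with the regularity of the free fields and a real scalar part.

\begin{theorem}\label{thm:1}
Let $|\delta|<\frac12$ and $\Lambda\in\{\T^2,\R^2\}$. For admissible initial data, \eqref{eq:main} almost surely has an $\cA$-valued solution for all $t\ge0$. For all $T,\kappa>0$ these solutions converge in probability, as $\eps\downarrow0$, in
\[
C\big([0,T];\,\CC^{-\kappa}_{\rm loc}(\Lambda;\cA)\times\CC_{\rm loc}^{\frac12+\delta-\kappa}(\Lambda;\cA^4)\big).
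\]
The limit does not depend on the regularisation.
\end{theorem}
\begin{proof}
See Theorem~\ref{thm:global}, which also gives uniqueness.
\end{proof}

The variance of the Wick square of $\bu^0$ behaves like $\sum_p\langle p\rangle^{-4-4\delta}$, so $\delta>-\frac12$ is the whole range in which it is finite.

\subsubsection{Correlation Functions}

The algebra $\cA$ has finite-dimensional representations $\pi_b$, indexed by a directed set $\Gamma$. For a random element $X$ of $\cA$ we set
\begin{equation}\label{eq:exp}
\langle X\rangle=\lim_{b\in\Gamma}\E\,\omega(\pi_bX)
\end{equation}
when the limit exists. On the $C^*$-algebra $\mathfrak A_\infty\subset\cA$ generated by the creation operators, the states $\omega\circ\pi_b$ converge pointwise to the vacuum state of \cite{CHP}. So \eqref{eq:exp} extends the usual expectation of Bochner integrable $\mathfrak A_\infty$-valued variables. An \emph{observable} is a finite product
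\[
\CO=\prod_i\phi(t_i,f_i)\prod_j\bu(t'_j,f'_j)
\]
of fields at arbitrary non-negative times, tested against smooth functions of space. We write $\langle\CO\rangle_N$ for its expectation along the Galerkin solution.

\begin{theorem}\label{thm:2}
Let $\Lambda=\T^2$ and $\delta\in[0,\frac12)$. Let $\phi_0\in\bigcap_{\kappa>0}\CC^{-\kappa}$ be real, and let $\Upsilon_0=(L^{-1}\Psi)(0)$ be the free field. Then, for every observable, $\langle\CO\rangle_N$ exists and has a finite limit as $N\to\infty$.
\end{theorem}
\begin{proof}
Combine Proposition~\ref{prop:zakai} and Theorem~\ref{thm:conv}.
\end{proof}

To start the dynamic in the interacting state, let $\phi_0$ be an independent Gaussian field with covariance $(2A_B)^{-1}$, and put
\begin{equation}\label{eq:w}
w_N=\exp\Big(-\int_{\T^2}\Big[\frac\lambda2\phi^{:4:}+2g\phi\,\big(q(\bu,\bu)-c^2\big)-gc^3\phi^2\Big]_{t=0}\Big),\qquad
\langle\CO\rangle_N^{\rm eq}=\frac{\E_{\phi_0}\langle\CO w_N\rangle_N}{\E_{\phi_0}\langle w_N\rangle_N}.
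\end{equation}
At time zero these are the cut-off Schwinger functions of the weight $e^{-2\mathcal S}$. The factor $2$ comes from the unit strength of the noises.

\begin{theorem}\label{thm:3}
Let $\Lambda=\T^2$, $\delta=0$ and $\mathcal Q=D^{-1}$. For every observable, $\langle\CO\rangle^{\rm eq}_N$ has a finite limit, which is invariant under translation of all the times. In particular, at every time the equal-time correlation functions are the Schwinger functions of the Higgs--Yukawa$_2$ model.
\end{theorem}
\begin{proof}
This is proved in Section~\ref{sec:stat}.
\end{proof}

Theorem~\ref{thm:1} rests on the splitting of a Grassmann number into its scalar ``body'' and a nilpotent part \cite{DeW}. The body solves a $\Phi^4_2$ equation, which we treat along the lines of \cite{MW}. The rest solves a triangular linear system, for which we use the time-dependent weights of \cite{HL}.

Nilpotency gives no control as $n\to\infty$, so Theorems~\ref{thm:2} and~\ref{thm:3} need a different argument. We move the force exerted by the fermions into a Girsanov weight. Given the boson, the fermionic moments then solve a linear equation on a Fock space, analogous to the Zakai equation of filtering theory \cite{Zak}. A time-dependent dressing transformation, in the spirit of Glimm \cite{Gli}, removes its divergences. The Pauli principle bounds the growth rate of the dressed solution by a power of the boson slightly above $4$, while the quartic interaction controls the time integral of the power $6$. An argument in the style of Nelson \cite{Nel} combines these facts.

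\begin{remark}
We do not construct correlation functions in infinite volume or for the mollified equation, and we do not prove convergence to equilibrium. In Theorems~\ref{thm:2} and~\ref{thm:3} the limit \eqref{eq:exp} is taken before $N\to\infty$.
\end{remark}

\subsection{Notations and Conventions}

We fix $T>0$, and write $L^rE$ and $CE$ for spaces of $E$-valued functions on $[0,T]$. The inverses of $L$ and $L_B$ with zero data at time $0$ are $\CI$ and $\CI_B$. The Hermite polynomials with variance $c^1$ are denoted by $X^{:j:}$. We freely use the standard product, embedding, interpolation and heat flow estimates in Besov spaces \cite{BCD}. The product estimates hold, with the same proof, when one factor is vector-valued.

Let $\CC^\alpha=B^\alpha_{\infty,\infty}$, and let $(\chi_z)_{z\in\Z^2}$ be a smooth partition of unity by non-negative translates. For a weight $\varpi$, the norm of $\CC^\alpha(\varpi)$ is $\sup_z\varpi(z)^{-1}\|\chi_zf\|_{\CC^\alpha}$. A subscript $\rp$ denotes the intersection over the weights $\langle z\rangle^a$, $a>0$. A subscript $\re$ denotes the union over the weights $e_\ell(z)=e^{\ell\langle z\rangle}$, $\ell>0$. For all these weights $e^{t\Delta}$ gains $\gamma$ derivatives at the cost $t^{-\gamma/2}$. An exponent $\alpha-$ denotes the intersection over all smaller exponents, and
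\[
\mathcal W=\bigcap_{r<\infty}L^r\CC_\rp^{0-}.
\]
Functions on $\T^2$ are viewed as periodic, and weights are then irrelevant. For every $\kappa>0$ we have $P_N\to1$ in operator norm from $\CC^\alpha(\T^2)$ to $\CC^{\alpha-\kappa}(\T^2)$.

\section{The Extended CAR Algebra and the Noise}\label{sec:alg}

We recall the construction of \cite[Section~2]{CHP}. Let $\mathfrak h=L^2(\R;H^{-1/2-\delta}(\Lambda;\C^4))$, with inner product $\langle f,A^{-1/2-\delta}f'\rangle_{L^2}$. Let $\mathcal A$ be its CAR algebra, acting on the Fock space with vacuum $\mathbf 1$. The noise is
\[
\Psi(f)=\alpha^\dagger(f)+\alpha(\overline{Uf}),\qquad U=A^{1/2}\begin{pmatrix}0&-\mathcal Q\\ \mathcal Q^T&0\end{pmatrix}.
\]
The map $f\mapsto\overline{Uf}$ is antiunitary with square $-1$. Let $\Gamma$ be the set of its finite-dimensional invariant subspaces, which we call points. Let $\Gamma_n$ consist of those of dimension at most $n$. This is the largest filtration allowed in \cite{CHP}, so Theorem~\ref{thm:1} passes to all the others.

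On the free $*$-algebra over $\mathfrak h$, set $\pi_b\alpha^\dagger(f)=\alpha^\dagger(P_bf)\in\mathcal A$, with $P_b$ the orthogonal projection onto $b$. Put $\|X\|_n=\sup_{b\in\Gamma_n}\|\pi_bX\|$. Then $\cA_n$ is the Hausdorff completion for $\|\cdot\|_n$, and $\cA=\varprojlim\cA_n$. Let $\mathscr G\subset\cA$ be the closed algebra generated by the centre and the $\Psi(f)$.

Choose an orthonormal basis of $b$ with $e_{2j}=\overline{Ue_{2j-1}}$, and put $\vartheta_i=\Psi(e_i)$. Then
\begin{equation}\label{eq:CM}
\pi_b\Psi=\sum_{i\le\dim b}\vartheta_ik_i,\qquad k_i=A^{-1/2-\delta}\bar e_i,\qquad\|k_i\|_{L^2(\R;H^{1/2+\delta})}\lesssim1 .
\end{equation}
The $\vartheta_i$ generate the Grassmann algebra $\pi_b\mathscr G$, and up to unitary equivalence they depend only on $\dim b$. Hence on $\mathscr G$ the seminorm $\|\cdot\|_n$ is equivalent to the supremum, over $b\in\Gamma_n$, of the coefficients of the monomials in the $\vartheta_i$. The coefficient of $1$ is called the \emph{body}. Initial data are \emph{admissible} if $\phi_0\in\CC_\rp^{0-}(\Lambda;\mathscr G)$ is even with real body at every point, and $\Upsilon_0\in\CC_\rp^{1/2+\delta-}(\Lambda;\mathscr G^4)$ is odd.

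The anticommutator $[\alpha(\overline{Uf}),\alpha^\dagger(f')]_+$ is central in $\cA$, and its value at $b$ is $\omega(\pi_b(\Psi(f)\Psi(f')))$. We can therefore lift $c^2,c^3$ to functions $\bc^2,\bc^3$ of space-time, with self-adjoint central values, by replacing $\omega$ in \eqref{eq:ct} with $\operatorname{Re}\omega\circ\pi_b$ at each point $b$.

\begin{remark}\label{rem:real}
Let $\mathsf j$ be complex conjugation followed by the exchange of the two components of each spinor. It commutes with $\bD$, $\mathcal Q$ and the regularisations, and the exchange preserves $q$. Hence $c^2$ and $c^3$ are real, and $\bc^2,\bc^3$ do lift them. In \cite{CHP}, $c^2$ is lifted without taking the real part. The two lifts agree at every $\mathsf j$-invariant point. At the other points, the real part keeps the body of $\phi$ real.
\end{remark}

Fix $\beta\in(0,\frac1{20}]$ with $2\beta<\frac12+\delta$, and define $r>2$ by $\frac2r=\frac12-\delta+2\beta$.

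\begin{lemma}\label{lem:noise}
Uniformly in $b\in\Gamma_n$, the coefficients of $\Upsilon^0$, $\bu^0$, $\bc^2$ and $\bc^3$ are bounded, and converge as $\eps\downarrow0$, in the unweighted spaces $C\CC^{1/2+\delta-}$, $L^r\CC^\beta$, $L^{r/2}\CC^\beta$ and $L^r\CC^\beta$ respectively. The limits do not depend on the regularisation.
\end{lemma}
\begin{proof}
By \eqref{eq:CM}, $L^{-1}k_i$ is bounded in $L^2(\R;H^{5/2+\delta})\cap H^1(\R;H^{1/2+\delta})$, hence in $CH^{3/2+\delta}\subset C\CC^{1/2+\delta}$. The same holds for the coefficients of $\bu^1$, because $\bD L^{-1}\bD$ is a bounded Fourier multiplier. By interpolation, $\bD L^{-1}k_i$ is bounded in $L^rH^{1+2\beta}\subset L^r\CC^{2\beta}$.

Both regularisations are bounded multipliers. At time frequency $\nu$ and space frequency $p$ they differ from $1$ by $O(\eps^\kappa(|\nu|^{1/2}+|p|)^\kappa)$, for any $\kappa\in(0,1]$. This gives convergence, uniformly in $k_i$, after an arbitrarily small loss of regularity. Finally, $\pi_b\bc^2$ and $\pi_b\bc^3$ are real parts of sums of $O(n)$ products of these coefficients.
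\end{proof}

For the boson we use the classical fact that $Z^0$ converges in probability in $C\CC^{0-}_\rp$, and each $(Z^0)^{:j:}$ in $\mathcal W$, to limits independent of the regularisation. See \cite{DPD}, \cite[Section~5]{MW} and \cite[Section~10]{Hai}. The weighted statement follows from the local one by stationarity and the finiteness of all moments.

\section{Global Solution Theory}

In this section $\kappa\le\beta/2$ is small.

\subsection{Two Scalar Equations}

\begin{lemma}\label{lem:lin}
Let $p\in[2,\infty]$. Suppose that either $\partial=J'$ and $V\in L^2\CC_\rp^{-\kappa}$, or $\partial=\bD J$ and $V\in L^4\CC^{-\kappa}_\rp$. For $F\in L^p\CC^\beta(e_\ell)$, the equation $w=F+\CI\partial(Vw)$ has a unique solution in $L^p\CC^\beta_\re$. It satisfies
\[
\|w\|_{L^p\CC^\beta(e_{\ell+T})}\lesssim\|F\|_{L^p\CC^\beta(e_\ell)},
\]
uniformly in $\eps$ and for $V$ in bounded sets. The same holds for $\CI_B$.
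\end{lemma}
\begin{proof}
Measure $w_t$ in $\CC^\beta(e_{\ell+t})$ and $V_t$ in $\CC^{-\kappa}(\langle\cdot\rangle^{1/20})$. We have $\langle z\rangle^{1/20}e_{\ell+t'}\lesssim(t-t')^{-1/20}e_{\ell+t}$, and the projections cost at most $\kappa$ derivatives. Therefore
\[
\|\CI\partial(Vw)_t\|\lesssim\int_0^t(t-t')^{-\gamma}\|V_{t'}\|\,\|w_{t'}\|\,dt',
\]
with $\gamma=\frac1{10}$ in the first case and $\gamma=\frac35$ in the second. As $\mu\to\infty$, the function $t^{-\gamma}e^{-\mu t}$ tends to zero in $L^2$, respectively $L^{4/3}$. By the inequalities of H\"older and Young, $w\mapsto\CI\partial(Vw)$ is a contraction on $L^p$ with time weight $e^{-\mu t}$ once $\mu$ is large.
\end{proof}

\begin{lemma}\label{lem:body}
Let $f_0,f_1,f_2\in\mathcal W$, $a_0\in L^2\CC^\beta_\rp$ and $a_1\in L^2\CC^\beta$ be real. Then
\begin{equation}\label{eq:body}
L_Bv=-\lambda v^3+f_2v^2+(f_1+a_1)v+f_0+a_0,\qquad v(0)=0,
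\end{equation}
has a unique solution in $C\CC^\beta_\rp$. On bounded sets of data, the solution is bounded and is a uniformly continuous function of the data in $L^2\CC_\rp^{-\kappa}$. On $\T^2$, applying $P_{2N}$ to the right-hand side changes the solution by $o(1)$, uniformly on bounded sets of data.
\end{lemma}
\begin{proof}
First let the data be smooth and periodic with some period. The maximum principle gives a global classical solution, and we bound it independently of the period. Fix an integer $n\ge1$ and set
\[
\varpi=\sum_z\langle z\rangle^{-3}\chi_z,\qquad \CD_z=1+\int_{\operatorname{supp}\chi_z}\big(v^{2n-2}|\nabla v|^2+v^{2n+2}\big).
\]
For $k=2n-1+j$ with $j\in\{0,1,2\}$, we have $\|\chi_zv^k\|_{L^1}\lesssim\CD_z^{1-1/(2n+2)}$ and $\|\chi_zv^k\|_{W^{1,1}}\lesssim\CD_z$. Interpolating halfway gives, for any $a,\eta>0$,
\[
|\langle f_j,\chi_zv^k\rangle|\le\eta\CD_z+C_\eta\big(\langle z\rangle^a\|f_j\|_{\CC^{-1/4}(\langle\cdot\rangle^a)}\big)^{4n+4}.
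\]
Take $a<1/(4n+4)$ and test \eqref{eq:body} against $\varpi v^{2n-1}$. Since $|\Delta\varpi|\lesssim\varpi$, we obtain
\[
\frac d{dt}\int\varpi v^{2n}+c\sum_z\langle z\rangle^{-3}\CD_z\lesssim\big(1+\|a_1\|_\infty+\|a_0\|_{L^{2n}(\varpi)}\big)\Big(1+\int\varpi v^{2n}\Big)+\sum_j\|f_j\|^{4n+4}_{\CC^{-1/4}(\langle\cdot\rangle^a)} .
\]
Gronwall's lemma yields $\|\chi_zv\|_{L^\infty L^{2n}}\lesssim\langle z\rangle^{3/(2n)}$. The case $n=1$ also yields $\|\chi_zv\|_{L^2H^1}\lesssim\langle z\rangle^{3/2}$. Interpolation with parameter $1/n$ gives $\|\chi_zv\|_{L^nB^{1/n}_{n,\infty}}\lesssim\langle z\rangle^{3/n}$. For large $n$, the product estimates and Besov embedding now bound the right-hand side of \eqref{eq:body} in $L^2\CC^{-7/n}(\langle\cdot\rangle^{9/n})$. So $v$ is bounded in $C\CC^\beta(\langle\cdot\rangle^{9/n})$ for all large $n$, that is, in $C\CC^\beta_\rp$.

The difference of two solutions $v,v'$ solves a linear equation with potential
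\[
-\lambda(v^2+vv'+v'^2)+f_2(v+v')+f_1+a_1\in L^2\CC_\rp^{-\kappa}.
\]
Lemma~\ref{lem:lin} gives uniqueness, and Lipschitz dependence on the data in an exponential weight. Together with the a priori bound, this gives uniform continuity in every polynomial weight. General data are handled by mollifying and periodising them.

For the last claim, apply the same difference estimate up to the first time at which the projected and unprojected solutions are at distance $1$ in $\CC^\beta$. The additional forcing is $o(1)$ in $L^2\CC^{-2\kappa}$, so for large $N$ that time is not reached.
\end{proof}

\subsection{Solving the Equation in $\cA$}

Fix a point $b$ and omit $\pi_b$ from the notation. Let $\varphi_0$ be the body of $\phi_0$, and set
\begin{equation}\label{eq:Z}
Z=Z^0+e^{-tA_B}\big(J'\varphi_0-Z^0(0)\big),\qquad X=Z+g\,\CI_BJ'(\bc^2+\bc^3Z).
\end{equation}
Write $\phi=\varphi+w$, where $\varphi=X+v$ is the body. Then \eqref{eq:main} is equivalent to
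\begin{align}
L_Bv&=J'\big[-\lambda(v^3+3Xv^2+3X^{:2:}v+X^{:3:})+g\bc^3(v+X-Z)\big],\label{eq:v}\\
L_Bw&=-J'\big[(3\lambda\varphi^{:2:}-g\bc^3)w+3\lambda\varphi w^2+\lambda w^3+gq(\bu,\bu)\big],\label{eq:soul}\\
\Upsilon&=\Upsilon^0+e^{-tA}\big(J\Upsilon_0-\Upsilon^0(0)\big)-g\,\CI J(\varphi\bu+w\bu),\qquad\bu=\bD\Upsilon,\label{eq:ferm}
\end{align}
with $v(0)=0$, $w(0)=J'(\phi_0-\varphi_0)$ and $\varphi^{:2:}=X^{:2:}+2Xv+v^2$. With $J=J'=1$ and the limiting noises, this system defines the renormalised equation at $\eps=0$.

\begin{theorem}\label{thm:global}
For $\eps\ge0$ and at every point, \eqref{eq:v}--\eqref{eq:ferm} has a unique solution with $v\in C\CC^\beta_\rp$, $w\in L^{20}\CC^\beta_\re$ and $\bu\in L^r\CC_\re^\beta$. These solutions are the images under the $\pi_b$ of one $\cA$-valued pair $(\phi,\Upsilon)$. As $\eps\downarrow0$, this pair converges to the one for $\eps=0$ in the sense of Theorem~\ref{thm:1}.
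\end{theorem}
\begin{proof}
Call a quantity \emph{stable} in a space if it is bounded there, and converges in probability as $\eps\downarrow0$, uniformly in $b\in\Gamma_n$.

For each $p<\infty$, the term $Z-Z^0$ is stable in $L^p\CC_\rp^{1/p}$. By Lemma~\ref{lem:noise}, $X-Z$ is stable in $C\CC_\rp^\beta$. The binomial formula for Hermite polynomials then shows that each $X^{:j:}$ is stable in $\mathcal W$. All data in \eqref{eq:v} are real. By Lemma~\ref{lem:body}, $v$ is stable in $C\CC^\beta_\rp$, and hence $\varphi,\varphi^{:2:}$ are stable in $\mathcal W$. For fixed $N$, the Galerkin version of \eqref{eq:v} does not explode, as one sees by testing it against $v$.

Now decompose $w$ and $\bu$ by their degree in the $\vartheta_i$. The former has even degrees $k\ge2$ and the latter has odd degrees. In degree $k$, the terms $w^2$, $w^3$, $q(\bu,\bu)$ and $w\bu$ involve only components of degree below $k$. So each component solves an equation covered by Lemma~\ref{lem:lin}, with potential $g\bc^3-3\lambda\varphi^{:2:}$ or $-g\varphi$. Assume that the lower components are stable in the stated spaces. We check the inhomogeneous terms.

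In \eqref{eq:soul}, the heat flow of $w(0)$ is stable in $L^{20}\CC_\rp^\beta$, because $10\beta<1$. The terms $\varphi w^2$ and $w^3$ are stable in $L^5\CC_\re^{-\kappa}$, and $q(\bu,\bu)$ is stable in $L^{r/2}\CC^\beta_\re$. Since $r>2$, the operator $\CI_BJ'$ maps both spaces into $C\CC^\beta_\re$.

In \eqref{eq:ferm}, after applying $\bD$, the initial data contribute $O(t^{-(1/2-\delta+\beta+\kappa)/2})$ in $\CC_\rp^\beta$. This is in $L^r$ by the choice of $r$. The product $w\bu$ is stable in $L^{r'}\CC^\beta_\re$, where $\frac1{r'}=\frac1r+\frac1{20}$. By Young's inequality, $\CI\bD J$ maps this space into $L^r\CC^\beta_\re$.

Lemma~\ref{lem:lin}, applied to the components and to their differences, closes the induction after at most $n$ steps. We then insert the result into the equations once more. The linear term of \eqref{eq:soul} is stable in $L^{20/11}\CC_\re^{-\kappa}$, so $\phi$ is stable in $C\CC^{0-}_\re$. The term $\CI J(\phi\bu)$ is stable in $C\CC_\re^{2-2/r'-}$, and $2-\frac2{r'}>\frac12+\delta$. So $\Upsilon$ is stable in $C\CC_\re^{1/2+\delta-}$.

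It remains to see that the family indexed by $b\in\Gamma_n$ takes values in $\cA_n$. Let $\eps>0$ and $\Lambda=\T^2$. The estimates above give a local solution by Picard iteration in the Banach algebra $\cA_n$. Its images are the solutions just constructed, so their uniform bounds prevent it from exploding. On $\R^2$, cut off and periodise the smooth noises, the counterterms and the initial data. By the same stability estimates, the resulting $\cA_n$-valued solutions converge uniformly in $b\in\Gamma_n$ as the period grows. The case $\eps=0$ is again a uniform limit. By uniqueness the solutions are compatible in $n$, so they define a solution in $\cA$.
\end{proof}

\section{Correlation Functions at Fixed Cut-off}

From now on we are in the setting of Theorem~\ref{thm:2}, with the Galerkin regularisation. All times in $\CO$ are less than $T$. We write $dW=\xi\,dt$, and $E_N$ for the real functions in the range of $P_{2N}$. In this section only, constants may depend on $N$.

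\subsection{A Girsanov Formula}

For a path $\gamma\in CE_N$, let $\bu[\gamma]=\bu^0+\mathbf z$, where $\mathbf z$ solves the linear equation
\[
L\mathbf z=-g\bD P_N\big(\gamma(\bu^0+\mathbf z)\big),\qquad\mathbf z(0)=0,
\]
in $\mathcal A$. Put $\eta[\gamma]=-gq(\bu[\gamma],\bu[\gamma])$, which has frequencies at most $2N$. Let $\CO[\gamma]$ be $\CO$ evaluated at $(\gamma,\bu[\gamma])$. Define a real process $\tilde\varphi$, and a process $\mathcal E$ in the Fock space of $\mathfrak h$, by $\tilde\varphi(0)=P_{2N}\phi_0$, $\mathcal E_0=\mathbf1$ and
\begin{equation}\label{eq:tilde}
L_B\tilde\varphi=P_{2N}\big(-\lambda\tilde\varphi^{:3:}+gc^2+gc^3\tilde\varphi+\xi\big),\qquad d\mathcal E=\int_{\T^2}\eta[\tilde\varphi](x)\,\mathcal E\,dW(x).
\end{equation}

\begin{lemma}\label{lem:girs}
The limit $\langle\CO\rangle_N$ exists and equals $\E\langle\mathbf1,\CO[\tilde\varphi]\mathcal E_T\rangle$.
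\end{lemma}
\begin{proof}
The body $\varphi^b$ of $\pi_b\phi$ solves the first equation in \eqref{eq:tilde} with $\pi_b\bc^j$ in place of $c^j$. These coefficients are bounded uniformly in $b$. Testing the equation for $\varphi^b-P_{2N}W$ against this difference gives
\begin{equation}\label{eq:sup}
\|\varphi^b\|_\infty\lesssim1+\|P_{2N}\phi_0\|_\infty+\|P_{2N}W\|_\infty ,
\end{equation}
and likewise for $\tilde\varphi$. So these norms have Gaussian tails.

Fix $b$ and write $\pi_b\eta[\gamma]=\sum_j\zeta_j\eta^j[\gamma]$, where $(\zeta_j)$ is a real basis of the even elements of $\pi_b\mathscr G$ with zero body. The $\eta^j$ are smooth, adapted and $E_N$-valued. At time $t$, they and each of their Fr\'echet derivatives are bounded by $C\exp(C\int_0^t\|\gamma\|)$. Multiply them by a smooth cut-off in $\int_0^t\|\gamma\|^2$, which makes them bounded with bounded derivatives. For real $z_j$, let $\gamma^z$ solve the equation of $\varphi^b$ with the extra drift $\sum_jz_j\eta^j[\gamma^z]$. Girsanov's theorem gives
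\[
\E\,\pi_b\CO[\gamma^z]=\E\big[\pi_b\CO[\varphi^b]\,\mathcal E^z_T\big],
\]
where $\mathcal E^z$ is the stochastic exponential of $\sum_jz_j\int\langle\eta^j[\varphi^b],dW\rangle$.

The derivative of $\gamma\mapsto-\lambda P_{2N}\gamma^3$ is non-positive. So the $z$-derivatives of $\gamma^z$ are polynomially bounded in $\|\gamma^z\|_\infty$, and we may differentiate under both expectations. At $z=0$ these derivatives are bounded by $C\exp(C\|\varphi^b\|_\infty)$, uniformly in the cut-off. By \eqref{eq:sup} and the Burkholder inequality, the identity therefore holds without cut-off, as an identity of formal power series in $z$. Now substitute the commuting nilpotent elements $\zeta_j$ for the $z_j$. This turns $\gamma^z$ into $\pi_b\phi$, by uniqueness. We obtain the claimed formula at the point $b$.

Along $\Gamma$, we have $\pi_b\bu^0\to\bu^0$ in operator norm and $\pi_b\bc^j\to c^j$, uniformly on $[0,T]\times\T^2$. Indeed $P_b\to1$ uniformly on compact subsets of $\mathfrak h$. Hence $\varphi^b\to\tilde\varphi$. There are only finitely many monomials $\mathbf z^I$ in the Fourier modes of $\mathbf z$, since these anticommute. The vector $(\mathbf z^I\mathcal E)_I$ therefore solves a closed \emph{linear} It\^o equation. Its coefficients are polynomial in $\bu^0$. The drift is affine in the boson, and the diffusion coefficient does not depend on it. By Gronwall's lemma and \eqref{eq:sup}, the solutions at the points $b$ are bounded in every $L^p$ and converge to $(\mathbf z^I\mathcal E)_I$.

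Order the fermionic factors of $\CO$ by time. Inserting one of them acts on this vector by a bounded matrix, and commutes with $\eta$. The argument can thus be repeated on each interval between insertions.
\end{proof}

\subsection{The Equation for the Fermionic Moments}

For the rest of the article we fix
\[
\kappa=10^{-5},\qquad s=10\kappa,\qquad\theta=15\kappa .
\]
What matters is that these numbers are small and that $s<\theta<2s$. Let $\CF$ be the antisymmetric Fock space over $H^s(\T^2;\C^4)$, with vacuum $\Omega$ and number operator $\mathcal N$. Its creation operators satisfy $\|a^*(f)\|=\|f\|_{H^s}$. All vectors below involve finitely many Fourier modes. On them we define $a_\alpha(x)$ by $a_\alpha(x)\Omega=0$ and $[a_\alpha(x),a^*(f)]_+=f_\alpha(x)$. In terms of normalised annihilation operators,
\begin{equation}\label{eq:a}
a_\alpha(x)=\sum_p\langle p\rangle^{-s}e^{2\pi ip\cdot x}a_{p\alpha}.
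\end{equation}
For an antisymmetric kernel $C_{\alpha\alpha'}(x,x')$, let $\pc(C)$ be the pair creation operator with
\[
[a_\alpha(x),\pc(C)]=a^*\big(C_{\cdot\,\alpha}(\cdot,x)\big)=:a_\alpha^*[C](x).
\]
We put $\dg C(x)=C_{31}(x,x)+C_{42}(x,x)$ and $A^{(2)}=A\otimes1+1\otimes A$. For a four-component operator field $\mathsf f$, let
\[
\sF_\varphi(\mathsf f)=-g\sum_\alpha\int a^*(\bD P_N\delta_{x,\alpha})\,\varphi(x)\,\mathsf f_\alpha(x)\,dx ,
\]
so that $\sF_\varphi(a)=-g\,d\Gamma(\bD P_N\varphi)$. Let $S$ be the equal-time covariance of $\bu^0$. Its $u\bar u$ block is $P_NDA^{-\delta}\mathcal QD/(2A)$. Hence
\[
|\hat S(p)|\lesssim\langle p\rangle^{-1},\qquad\dg S=c^2 .
\]

Let $Y=\mathcal Y\xi$, where $\mathcal Y$ is a real causal convolution on $E_N$, started at time $0$, whose kernel is smooth on $[0,T]$. It is chosen in \eqref{eq:Y} below. The \emph{reference process} $\varphi$ and the \emph{moment vector} $\sm$ are defined by
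\begin{align}
L_B\varphi&=P_{2N}(-\lambda\varphi^{:3:}+\xi)+Y,\qquad\varphi(0)=P_{2N}\phi_0,\label{eq:ref}\\
d\sm&=\big[-d\Gamma(A)+\pc(A^{(2)}S)+\sF_\varphi(a)\big]\sm\,dt-\int\big[g\big(q(a,a)-c^2-c^3\varphi\big)+Y\big](x)\,\sm\,dW(x),\label{eq:zakai}
\end{align}
with $\sm_0=e^{\pc(S)}\Omega$. At each time $t'_j$ we apply $\int f_j'\cdot a$ to $\sm$. Up to a sign, we may assume that later fermions stand further left in $\CO$.

\begin{proposition}\label{prop:zakai}
With $\CZ_N=\langle\Omega,\sm_T\rangle$, one has $\langle\CO\rangle_N=\E\big[\CZ_N\prod_i\varphi(t_i,f_i)\big]$.
\end{proposition}
\begin{proof}
With $\bu=\bu[\tilde\varphi]$, define $\tilde\sm_t$ by
\[
\langle\Omega,a(x_1)\cdots a(x_k)\tilde\sm_t\rangle=\Big\langle\mathbf1,\bu(t,x_1)\cdots\bu(t,x_k)\prod_{t'_j\le t}\bu(t_j',f_j')\,\mathcal E_t\Big\rangle .
\]
It has the stated jumps, and Wick's rule gives the stated initial value. Over a time step of length $\tau$, the increment of $\bu$ consists of a drift and the integral of $\bD\Psi_\eps$. This integral has norm $O(\tau^{1/2})$, covariance $\tau A^{(2)}S$, and zero contraction with all earlier fields. Expanding to second order, as in the Grassmann It\^o formula of \cite{ABDG}, shows that $\tilde\sm$ solves \eqref{eq:zakai} with $\tilde\varphi$ in the drift and with diffusion coefficient $-gq(a,a)$.

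The drifts of \eqref{eq:tilde} and \eqref{eq:ref} differ by $gc^2+gc^3\varphi-Y$. The corresponding Girsanov density is a true martingale, because $(\varphi,Y)$ explodes under neither measure. Indeed, after the change of measure $Y$ solves a linear Volterra equation. Multiplying $\tilde\sm$ by this density gives \eqref{eq:zakai}, and Lemma~\ref{lem:girs} concludes the proof.
\end{proof}

\section{Stochastic Estimates}

All constants are now independent of $N$. We write $\|\cdot\|_*$ for the norm of $B^{-\kappa}_{4,\infty}(\T^2)$.

\subsection{The Linear Response of the Fermions}

For $K\ge1$, split $S=S^\le+S^>$ into its frequencies $|p|\le K$ and $|p|>K$. Put
\[
\mathsf h=a^*[S^>],\qquad\mathsf s=-gq(\mathsf h,\mathsf h).
\]
Both $\sF_\varphi(\mathsf h)$ and $\mathsf s(x)$ are pair creation operators. We can thus define a kernel $R=R^K$ by
\begin{equation}\label{eq:R}
d\pc(R)=\big[-\pc(A^{(2)}R)+\sF_\varphi(\mathsf h)\big]dt+\int\mathsf s(x)\,dW(x),\qquad R_0=0 .
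\end{equation}
This equation is linear, causal and translation invariant. Extending $\varphi$ and $\xi$ by zero outside $[0,T]$, we therefore have
\[
\dg R-c^3\varphi=\Sigma_K\varphi+\Pi_K\xi\qquad\text{on }[0,T],
\]
for two space-time Fourier multipliers $\Sigma_K$ and $\Pi_K$. They preserve real functions, by the symmetry in Remark~\ref{rem:real}. At frequency $(\nu,k)$ we write $\varrho=1+|\nu|^{1/2}+|k|$.

\begin{lemma}\label{lem:symb}
The symbols converge pointwise as $N\to\infty$. Uniformly in $K\ge K_0\ge1$,
\begin{align*}
|\Sigma_{K_0}|&\lesssim\log(\varrho+K_0),&|\Sigma_K-\Sigma_{K_0}|&\lesssim K^s\varrho^{-s},\\
|\Pi_K|&\lesssim(\varrho+K)^{-2}\log(1+\varrho),&|\Pi_K-\Pi_{K_0}|&\lesssim K^s\langle k\rangle^{-s}\varrho^{-2}.
\end{align*}
\end{lemma}
\begin{proof}
Let $A_p$ be the symbol of $A$. For a matrix $X$, let $\ell(X)=-g(X_{31}+X_{42}-X_{13}-X_{24})$. Solving \eqref{eq:R} gives
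\[
\Sigma_K(\nu,k)=\sum_{\substack{K<|p|\le N\\|p+k|\le N}}f_p(\nu,k)-\sum_{|p|\le N}f_p(0,0),\qquad f_p(\nu,k)=\frac{\ell\big(\bD(p+k)\hat S(p)\big)}{i\nu+A_p+A_{p+k}} .
\]
The second sum is $c^3$, since \eqref{eq:ct} defines $c^3$ as the stationary response to $\varphi\equiv1$.

We have $|f_p|\lesssim\langle p\rangle^{-1}(\langle p\rangle+\varrho)^{-1}\le\langle p\rangle^{s-2}\varrho^{-s}$, which gives the second bound. It also shows that the terms with $|p|\le2\varrho+K_0$ contribute $O(\log(\varrho+K_0))$ to $\Sigma_{K_0}$. For $|p|>2\varrho$ we have $|f_p(\nu,k)-f_p(0,0)|\lesssim\varrho\langle p\rangle^{-3}$, and the terms with $|p|\le N<|p+k|$ contribute $O(1\wedge|k|/N)$. This gives the first bound and the convergence of $\Sigma_K$.

Similarly, $\Pi_K(\nu,k)$ is a sum over $p+p'=k$ with $K<|p|,|p'|\le N$. By symmetry take $|p|\le|p'|$. The terms are $O(\langle p\rangle^{-1}\langle p'\rangle^{-1}(\varrho+|p|)^{-2})$. The third bound and the convergence follow from $\langle p'\rangle\gtrsim\langle p\rangle$. In $\Pi_K-\Pi_{K_0}$ only terms with $|p|\le K$ occur, and we use $\langle p'\rangle\gtrsim\langle p\rangle^{1-s}\langle k\rangle^s$.
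\end{proof}

For a large $K_0$, to be fixed independently of $N$, we choose
\begin{equation}\label{eq:Y}
\mathcal Y=-g\big(\Sigma_{K_0}(1-P_{K_0})\CI_B+\Pi_{K_0}\big)P_{2N}.
\end{equation}
For $K\ge K_0$, the part of the mean fermionic force that is not contained in $Y$ is
\begin{equation}\label{eq:y}
\begin{aligned}
y&=-g(\dg R-c^3\varphi)-Y\\
&=-g\Big[(\Sigma_K-\Sigma_{K_0})\varphi+(\Pi_K-\Pi_{K_0})\xi+\Sigma_{K_0}\big(\varphi-(1-P_{K_0})\CI_BP_{2N}\xi\big)\Big].
\end{aligned}
\end{equation}
The purpose of \eqref{eq:Y} is to make $y$ square integrable uniformly in $N$.

\subsection{The Reference Process}

The letter $\CX$ denotes non-negative random variables, changing from line to line, that are bounded in probability uniformly in $N$ and do not depend on $K$. To prepare for Theorem~\ref{thm:3}, we allow $\sm_0=e^{\pc(S)}G_0$ in two cases.
\begin{itemize}
\item[(D)] $\phi_0$ is deterministic and $G_0=\Omega$. In this case we set $\Phi_0=0$ and $h_0=0$ below.
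\item[(E)] $\phi_0$ is the Gaussian field of \eqref{eq:w}. The vector $G_0$ is a function of $\phi_0$, involves only the modes $|p|\le N$, and converges in probability in $\CF$. Moreover $\|G_0\|^2\le e^{\Phi_0(\phi_0)}$, where for each $\eta>0$ there is an $\CX$ such that
\begin{equation}\label{eq:Phi0}
\Phi_0(\phi_0+h_0)\le\CX+\eta\|h_0\|^2_{H^1}-\tfrac\lambda2\|P_{2N}h_0\|_{L^4}^4\qquad\text{for all real }h_0\in H^1 .
\end{equation}
\end{itemize}

The symbol of $\mathcal Y$ converges pointwise and is $O(\varrho^{-2}\log(1+\varrho))$. Hence $\E|\hat Y_t(k)|^2\lesssim\langle k\rangle^{-2}\log^2(2+|k|)$, and the Gaussian process $Y$ converges in probability in $L^pH^{-\kappa}$ for all $p<\infty$. So $\CI_BY$ converges in $C\CC^{1/2}$. From now on let $X=Z+\CI_BY$, with $Z$ as in \eqref{eq:Z}. Then the $X^{:j:}$ converge in $\mathcal W$. By Lemma~\ref{lem:body},
\begin{equation}\label{eq:phiconv}
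\varphi\text{ converges in probability in }C\CC^{0-}\text{ as }N\to\infty.
\end{equation}

For fixed $N$, both $\varphi$ and $y$ are continuous functions of $(\phi_0,W)$. We write $\varphi^h,y^h$ for their values at $(\phi_0+h_0,\xi+h)$, where $h\in L^2L^2$.

\begin{lemma}\label{lem:shift}
Let $v=\varphi^h-X$. There is an $\CX\ge1$, independent of $(h_0,h)$, such that $\CB=\CX+\|h\|^2_{L^2L^2}+\|P_{2N}h_0\|^4_{L^4}$ satisfies
\[
\|v\|^4_{L^\infty L^4}+\|v\|^6_{L^6L^4}\lesssim\CB,\qquad\|v\|^2_{H^{1/4}((0,T)\times\T^2)}\lesssim\CB^{2/3}.
\]
\end{lemma}
\begin{proof}
Write $P=P_{2N}$ and $F=3Xv^2+3X^{:2:}v+X^{:3:}$. Then
\[
L_Bv=-\lambda P(v^3+F)+(P+\mathcal Y)h,\qquad v(0)=Ph_0 .
\]
Let $\CD=1+\|Pv^3\|_2^2+\|v\nabla v\|_2^2+\|v\|_{H^1}^2$. Testing against $Pv^3+v$ gives
\[
\frac d{dt}\Big(\frac14\|v\|_4^4+\frac12\|v\|_2^2\Big)+c\CD\lesssim1+\|(P+\mathcal Y)h\|_2^2+\|F\|_{H^{-1/8}}\|Pv^3+v\|_{H^{1/8}} .
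\]
Since $\|v\|_4^4=\langle v,Pv^3\rangle\le\|v\|_4\|Pv^3\|_2$, we have $\|v\|_4^6\le\CD$. It follows that
\[
\|v^2\|_2\le\CD^{1/3},\qquad\|v^2\|_{H^1}\lesssim\CD^{1/2},\qquad\|v^3\|_{H^{1/2}}\lesssim\|v^3\|_{W^{1,4/3}}\lesssim\CD^{2/3}.
\]
By interpolation and the product estimate,
\[
\|F\|_{H^{-1/8}}\lesssim\CD^{17/48}\sum_{j=1}^3\|X^{:j:}\|_{\CC^{-1/16}},\qquad\|Pv^3+v\|_{H^{1/8}}\lesssim\CD^{26/48}.
\]
The exponents add up to less than $1$. Young's inequality gives $\|v\|_{L^\infty L^4}^4+\int_0^T\CD\lesssim\CB$, and so the first claim.

The equation now gives $\|\partial_tv\|^2_{L^2H^{-1}}\lesssim\CB$. Together with $\|v\|^2_{L^2H^1}\lesssim\CB$, this yields $\|v\|^2_{H^{1/2}((0,T)\times\T^2)}\lesssim\CB$. Interpolating with $\|v\|^2_{L^2L^2}\lesssim\CB^{1/3}$ gives the second claim.
\end{proof}

As in \cite{FO}, we convert such bounds into tail estimates by Borell's inequality \cite{Bor}, in the following form. Suppose that, on a set of Gaussian measure at least $\frac12$, one has $F(\cdot+h)\le a+\eta\|h\|^2$ for all Cameron--Martin vectors $h$. Then
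\begin{equation}\label{eq:borell}
\P(F>a+\eta t^2)\le e^{-t^2/2}\qquad\text{for all }t\ge0.
\end{equation}
Define the stopping time $\tau_K=\inf\{t:\|R^K_t\|_{H^{3/4}(\T^4)}\ge1\}$.

\begin{proposition}\label{prop:tails}
\begin{enumerate}
\item The variable $\sup_{t\le T}\|\varphi_t\|_*$ has Gaussian tails, uniformly in $N$.
\item One has $\P(\tau_K\le T)\lesssim\exp(-cK^{1/8})$.
\item For every $C$ there are $K_0$ and $C'$ such that, for all $K\ge K_0$,
\[
\E\exp\Big(3\Phi_0+C\int_0^T\big(\|\varphi_t\|_*^5+\|y_t\|_{L^2}^2\big)dt\Big)\le\exp(C'K^{1/10}).
\]
\item For fixed $K$, $R$ converges in probability in $CH^{3/4}$, and $y$ in $L^2L^2$, as $N\to\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma~\ref{lem:shift}, $\sup_t\|\varphi^h_t\|_*^2\lesssim\CX+\|h\|^2+\|h_0\|_{H^1}^2$. Apply \eqref{eq:borell}.

(2) The squared $H^{-9/8}(\T^4)$ norm of the kernel of $\sF_\varphi(\mathsf h)$ is at most a multiple of
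\[
\sum_k|\hat\varphi(k)|^2\sum_{|p|>K}\langle p\rangle^{-2}(\langle p\rangle+\langle k\rangle)^{-1/4}\lesssim K^{-1/8}\|\varphi\|_*^2 .
\]
By the heat flow estimate, its contribution to $\|R\|_{CH^{3/4}}$ is $O(K^{-1/16}\sup_t\|\varphi_t\|_*)$.

The rest of $R$ is Gaussian. Its coefficient at $(p,p')$ vanishes unless $|p|,|p'|>K$. It is $O(\langle p\rangle^{-1}\langle p'\rangle^{-1})$ times an Ornstein--Uhlenbeck process with rate $E=A_p+A_{p'}$. The squared supremum of that process has mean $O(E^{-1}\log(2+E))$. Summing over $p,p'$, the squared $CH^{3/4}$ norm of this part has mean $O(K^{-1/4})$. The claim follows from (1) and Fernique's theorem.

(3) Put
\[
X'=X-(1-P_{K_0})\CI_BP_{2N}\xi=e^{-tA_B}P_{2N}\phi_0+\CI_B(P_{K_0}P_{2N}\xi+Y).
\]
This is bounded in probability in $H^{1/4}((0,T)\times\T^2)$. Extension by zero is bounded on that space, so $\Sigma_{K_0}$ maps it into $L^2L^2$. Under the shift, the last argument in \eqref{eq:y} becomes $X'+v-(1-P_{K_0})\CI_BP_{2N}h$. Lemmas~\ref{lem:symb} and~\ref{lem:shift} give
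\[
\|y^h\|^2_{L^2L^2}\lesssim K^{2s}\|\varphi^h\|^2_{L^2H^{-s}}+\|(\Pi_K-\Pi_{K_0})\xi\|^2_{L^2L^2}+C_{K_0}(\CX+\CB^{2/3})+K_0^{-2}\|h\|^2,
\]
with an implicit constant independent of $K_0$. The second term has mean $O(K^{2s})$. The first is $O(K^{4s}+\int\|\varphi^h\|_*^5)$, and $\int\|\varphi^h\|_*^5\lesssim\CX+\CB^{5/6}$.

All the powers of $\CB$ are less than $1$, so they are bounded by $C_\eta+\eta\CB$ for any $\eta>0$. The term $\eta\|P_{2N}h_0\|_4^4$ is absorbed by \eqref{eq:Phi0}. Choose $K_0$ large and then $\eta$ small. On a set of probability at least $\frac12$, the shifted exponent is then at most $C'K^{1/10}+\frac14(\|h\|^2+2\langle h_0,A_Bh_0\rangle)$. The bracket is the squared Cameron--Martin norm, so \eqref{eq:borell} gives the claim.

(4) For $R$, use \eqref{eq:phiconv} and dominated convergence in the sums of (2). For $y$, take $h=h_0=0$. Then $X'+v$ converges in $L^2L^2$ and is bounded in probability in $H^{1/4}$, so it converges in $H^{1/8}$. Apply Lemma~\ref{lem:symb} and dominated convergence to \eqref{eq:y}.
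\end{proof}

\section{Removing the Cut-off}

\subsection{The Dressing Transformation}

For $K\ge K_0$ put
\[
G_t=e^{-\pc(S+R_t)}\sm_t,\qquad\mathsf b=a+a^*[S^\le+R].
\]
Since $\pc(\cdot)$ only creates particles, $\CZ_N=\langle\Omega,G_T\rangle$ for every $K$. Conjugation by $e^{\pc(S+R)}$ acts as
\begin{gather*}
a\mapsto\mathsf b+\mathsf h,\qquad d\Gamma(A)\mapsto d\Gamma(A)+\pc\big(A^{(2)}(S+R)\big),\\
q(a,a)\mapsto c^2+\dg R+{:}q(\mathsf b+\mathsf h,\mathsf b+\mathsf h){:}\,,
\end{gather*}
where the colons move creation operators to the left. It\^o's formula, with \eqref{eq:zakai} and \eqref{eq:R}, gives
\begin{equation}\label{eq:G}
dG=\big(-d\Gamma(A)+\sV\big)G\,dt+\int\sB(x)G\,dW(x),
\end{equation}
where
\[
\sB=y-g\big({:}q(\mathsf b+\mathsf h,\mathsf b+\mathsf h){:}-q(\mathsf h,\mathsf h)\big),\qquad
\sV=\sF_\varphi(\mathsf b)-\int\mathsf s(x)\Big(\sB(x)+\frac12\mathsf s(x)\Big)dx .
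\]
The integral in $\sV$ is the It\^o correction. The drift no longer contains the singular term $\sF_\varphi(\mathsf h)$, and the diffusion coefficient no longer contains $q(\mathsf h,\mathsf h)$.

\subsection{Operator Estimates}

Let $\sH=1+d\Gamma(A)$, and let $\CF^\alpha$ have the norm $\|G\|_\alpha=\|\sH^{\alpha/2}G\|_\CF$. In two dimensions the Pauli principle gives $(1+\mathcal N)^2\lesssim\sH$. We omit spinor indices.

\begin{lemma}\label{lem:fock}
For $\alpha>0$ and $\sigma\ge0$,
\begin{align}
\|a^*(f)G\|_{-\alpha-\sigma}&\lesssim\|f\|_{H^{s-\sigma}}\|G\|_{-\alpha},\label{F1}\\
\|a(\cdot)G\|_{B^s_{4,\infty}(\T^2;\CF)}&\lesssim\|G\|_{1/2+\kappa},\label{F2}\\
\|a(\cdot)a(\cdot)G\|_{L^2(\T^2;\CF^{-9\kappa})}&\lesssim\|G\|_{1-18\kappa},\label{F3}\\
\Big\|\int a^*(\bD\delta_x)F(x)\,dx\Big\|_{-1-12\kappa}&\lesssim\|F\|_{H^{-2\kappa}(\T^2;\CF)}.\label{F4}
\end{align}
\end{lemma}
\begin{proof}
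Below, $\mu$ and $\mu'$ are dyadic. Let $Q_\mu$ be the spectral projection of $\sH^{1/2}$ on $[\mu,2\mu)$. The operator $Q_\mu a^*(f)Q_{\mu'}$ vanishes unless $\mu'\le\mu$, and it only involves modes of $f$ with $|p|\lesssim\mu$. Its norm is therefore $O(\mu^\sigma\|f\|_{H^{s-\sigma}})$. Schur's test for the kernel $(\mu'/\mu)^\alpha\mathbf 1_{\mu'\le\mu}$ gives \eqref{F1}.

Let $a_\mu(x)$ be a Littlewood--Paley block of $a(x)$, and let $\mathcal N_\mu$ count the particles in its frequency support. By \eqref{eq:a} and the anticommutation relations,
\begin{equation}\label{eq:block}
\|a_\mu(x)\|\lesssim\mu^{1-s},\qquad\|a_\mu(\cdot)G\|_{L^2(\T^2;\CF)}\lesssim\mu^{-s}\|\mathcal N_\mu^{1/2}G\|_0\lesssim\mu^{-1-s}\|G\|_1 .
\end{equation}
Hence $\|a_\mu(\cdot)G\|_{L^4(\T^2;\CF)}\lesssim\mu^{-s}\|G\|_0^{1/2}\|G\|_1^{1/2}$. Applying this to each $Q_{\mu'}G$ and summing gives \eqref{F2}.

For \eqref{F3}, decompose both factors and anticommute the one of lower frequency to the left. By \eqref{eq:block},
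\[
\|aaG\|_{L^2(\T^2;\CF)}\lesssim\sum_\mu\mu^{1-2s}\|\mathcal N_\mu^{1/2}G\|_0\lesssim\|d\Gamma(A^{1-18\kappa})^{1/2}G\|_0\le\|\mathcal N^{9\kappa}G\|_{1-18\kappa}.
\]
The last step is H\"older's inequality for the sum over the particles. Apply this in each sector of fixed particle number, and use $\sH^{-9\kappa/2}\lesssim(1+\mathcal N)^{-9\kappa}$ on the output.

Finally, the pairing of the vector in \eqref{F4} with a vector $G'$ is bounded by a multiple of
\[
\sum_p\langle p\rangle^{1+s}\|a_pG'\|_0\|\hat F(p)\|_0\lesssim\|d\Gamma(A^{1+12\kappa})^{1/2}G'\|_0\,\|F\|_{H^{-2\kappa}(\T^2;\CF)} .
\]
Since $d\Gamma(A^\gamma)\le\sH^\gamma$ for $\gamma\ge1$, the claim follows by duality.
\end{proof}

\begin{proposition}\label{prop:op}
Let $\Phi=K^{1/10}+\|\varphi\|_*^5+\|y\|_{L^2}^2$. There is a constant $C$, independent of $N$, $K$ and $K_0$, such that up to time $\tau_K$ and for every $G$ with finitely many modes,
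\[
\|\sV G\|_{-1-\theta}+\|\sB G\|_{L^2(\T^2;\CF^{-\theta})}\le\tfrac14\|G\|_{1-\theta}+C\Phi^{1/2}\|G\|_{-\theta}.
\]
\end{proposition}
\begin{proof}
View a kernel as an $H^s$-valued function of its second variable. In $B^s_{4,\infty}(\T^2;H^s)$, the kernel $S^\le$ has norm $O(K^{2s})$. By Sobolev embedding, $R$ has norm $O(1)$ there up to time $\tau_K$. With \eqref{F2} this gives
\[
\|\mathsf b(\cdot)G\|_{B^s_{4,\infty}(\T^2;\CF)}\lesssim K^{2s}\|G\|_{1/2+\kappa}.
\]
Since $s>\kappa$, multiplication by $\varphi$ maps this space into $B^{-\kappa}_{2,\infty}(\T^2;\CF)$, with norm $O(\|\varphi\|_*)$. So \eqref{F4} bounds $\sF_\varphi(\mathsf b)G$ in $\CF^{-1-\theta}$.

Next, $S^>(\cdot,x)$ is bounded in $H^{-\kappa}$, uniformly in $x$. By \eqref{F1}, on the spaces $\CF^{-\alpha}$ with $\alpha>0$, the operator $\mathsf h(x)$ loses $11\kappa$ and $\mathsf s(x)$ loses $22\kappa$, uniformly in $x$.

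Write $\mathsf t=a^*[S^\le+R]$. Then $\sB-y$ is a linear combination of
\[
aa,\qquad\mathsf ta,\qquad\mathsf{tt},\qquad\mathsf{hb}.
\]
The first term is bounded by \eqref{F3}. The next two are bounded by H\"older's inequality in $x$, with both factors in $L^4$. For the last one we use that $\mathsf h(x)$ maps $\CF\subset\CF^{-\kappa}$ into $\CF^{-12\kappa}$. The It\^o correction is bounded in $\CF^{-59\kappa}$ by a multiple of $\|\sB G\|_{L^2(\T^2;\CF^{-\theta})}+\|G\|_{-\theta}$. Altogether, the left-hand side of the claim is at most a multiple of
\begin{equation}\label{eq:total}
\|G\|_{1-18\kappa}+K^{4s}(1+\|\varphi\|_*)\|G\|_{1/2+\kappa}+\|y\|_{L^2}\|G\|_{-\theta}.
\end{equation}
Now $1-18\kappa<1-\theta$, and $\|G\|_{1/2+\kappa}\le\|G\|_{-\theta}^{4/9}\|G\|_{1-\theta}^{5/9}$. Young's inequality concludes the proof, because
\[
\big(K^{4s}(1+\|\varphi\|_*)\big)^{9/2}\lesssim K^{180s}+\|\varphi\|_*^5\le\Phi .\qedhere
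\]
\end{proof}

\subsection{Convergence of the Weight}

\begin{theorem}\label{thm:conv}
Let $K_0$ be large enough. In both cases {\rm(D)} and {\rm(E)}, $\CZ_N$ converges in $L^{5/4}(\P)$. Consequently $\E[\CZ_N\prod_i\varphi(t_i,f_i)]$ converges.
\end{theorem}
\begin{proof}
Equation \eqref{eq:G} is finite-dimensional. It\^o's formula and Proposition~\ref{prop:op} give, up to time $\tau_K$ and between insertions,
\begin{equation}\label{eq:energy}
d\|G\|_{-\theta}^2+\|G\|^2_{1-\theta}\,dt\le C_*\Phi\|G\|^2_{-\theta}\,dt+d(\text{local martingale}).
\end{equation}
The constant $C_*$ does not depend on $K_0$. We fix $K_0$ by Proposition~\ref{prop:tails}(3) with $C=3C_*$.

An insertion applies $\int f\cdot(a+a^*[S+R])$ to $G$, with $f$ smooth. Before time $\tau_K$ this operator is bounded on $\CF^{-\theta}$, uniformly in $N$ and $K$. For the creation part this is \eqref{F1} with $\sigma=0$. For the annihilation part, $a_{p\alpha}$ has norm $O(\langle p\rangle^\theta)$ on $\CF^{-\theta}$.

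\emph{Uniform integrability.} Let $\Theta=\Phi_0(\phi_0)+C_*\int_0^T\Phi\,dt$. A non-negative local supermartingale is a supermartingale, so \eqref{eq:energy} gives $\E[e^{-\Theta}|\CZ_N|^2;\tau_K>T]\lesssim1$. By H\"older's inequality and Proposition~\ref{prop:tails}(3),
\[
\E\big[|\CZ_N|^{3/2};\tau_K>T\big]\lesssim(\E e^{3\Theta})^{1/4}\le\exp(CK^{1/10}).
\]
Recall that $\CZ_N$ does not depend on $K$. Let $K_j=2^jK_0$, and split according to the first $j$ with $\tau_{K_j}>T$. Such a $j$ exists, since $R^K=0$ for $K\ge N$. H\"older's inequality and Proposition~\ref{prop:tails}(2) give
\[
\sup_N\E|\CZ_N|^{4/3}\lesssim\sum_{j\ge0}\exp\big(CK_j^{1/10}-cK_j^{1/8}\big)<\infty .
\]

\emph{Convergence in probability.} Fix $K$, let primes refer to a second cut-off $N'$, and work up to time $\tau_K\wedge\tau'_K\wedge T$. The operators $\sV$ and $\sB$ are polynomials in $\varphi$, $y$, $S^\le+R$, $S^>$ and $P_N$, and \eqref{eq:total} was obtained by estimating each factor separately. Each factor converges in the norm used there. For $\varphi$, $y$ and $R$ this is \eqref{eq:phiconv} and Proposition~\ref{prop:tails}(4). The kernel $S^>(\cdot,x)$ converges in $H^{-\kappa}$, uniformly in $x$. The projection $P_N$ converges in norm from $B^{-\kappa}_{2,\infty}$ to $H^{-2\kappa}$.

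By \eqref{eq:energy}, $G'$ is bounded in probability in $L^\infty\CF^{-\theta}\cap L^2\CF^{1-\theta}$. Hence
\[
\mathsf e=\|(\sV-\sV')G'\|^2_{-1-\theta}+\|(\sB-\sB')G'\|^2_{L^2(\T^2;\CF^{-\theta})}
\]
satisfies $\int\mathsf e\,dt\to0$ in probability as $N,N'\to\infty$. Proposition~\ref{prop:op}, applied to $G-G'$, gives
\[
d\|G-G'\|_{-\theta}^2\le C\big(\Phi\|G-G'\|_{-\theta}^2+\mathsf e\big)dt+d(\text{local martingale}).
\]
Stop when $\int\Phi\,dt$ exceeds a large constant or $\int\mathsf e\,dt$ exceeds a small one. The maximal inequality for supermartingales shows that $\sup_t\|G-G'\|_{-\theta}\to0$ in probability on any interval without insertions, provided that this holds at its initial time. The initial vectors and the insertion operators converge, so we can iterate over the intervals.

Thus $\CZ_N-\CZ_{N'}\to0$ in probability on $\{\tau_K\wedge\tau_K'>T\}$. As $K\to\infty$, the probability of this event tends to $1$ uniformly in $N,N'$. So $\CZ_N$ is Cauchy in probability, and hence in $L^{5/4}$. The bosonic factor converges in $L^5$, by \eqref{eq:phiconv} and Proposition~\ref{prop:tails}(1).
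\end{proof}

\section{The Stationary State}\label{sec:stat}

Let $\delta=0$ and $\mathcal Q=D^{-1}$, and write $\phi=P_{2N}\phi_0$. The $u\bar u$ block of $S$ is now $\frac12P_N(D^*)^{-1}$. For fixed $\phi_0$, the weight $w_N$ is a polynomial in $\bu(0)$. So Proposition~\ref{prop:zakai} applies to $\CO w_N$, with $\sm_0$ replaced by the moment vector of $\omega(\,\cdot\,w_N)$. The estimates in the next proof follow Seiler \cite{Sei}, and the shift bound is of the type used in \cite{BG}.

\begin{lemma}\label{lem:init}
After multiplication by a positive constant depending on $N$, the vector $G_0=e^{-\pc(S)}\sm_0$ satisfies {\rm(E)}. Moreover $\langle\Omega,G_0\rangle\ge0$, and neither this variable nor its limit vanishes almost surely.
\end{lemma}
\begin{proof}
Let $\sT=gP_N(D^*)^{-1}\phi P_N$, acting on $H^s$, and let $\sQ=-\frac12\sT(D^*)^{-1}$, mapping $H^{-s}$ to $H^s$. Gaussian Berezin integration gives the factor $\det(1+\sT)$, and changes the $u\bar u$ covariance by $(1+\sT)^{-1}\sQ$. From \eqref{eq:ct},
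\[
2gc^2\!\int\phi=-\tr\sT,\qquad c^3=\frac g2\sum_{|p|\le N}\tr D^*(p)^{-2}.
\]
Hence $gc^3\int\phi^2-\frac12\tr\sT^2=\sum_k\sigma_N(k)|\hat\phi(k)|^2$, where
\[
\sigma_N(k)=\frac{g^2}2\Big(\sum_{|p|\le N}\tr D^*(p)^{-2}-\sum_{|p|,|p+k|\le N}\tr D^*(p)^{-1}D^*(p+k)^{-1}\Big).
\]
As in Lemma~\ref{lem:symb}, the real symbol $\sigma_N(k)$ converges pointwise and is $O(\log(2+|k|))$. Up to a positive constant, we obtain $G_0=e^{\mathcal V}\,\Xi(\sT,\sQ)$, with
\begin{align*}
\mathcal V&=-\frac\lambda2\int\phi^{:4:}+\sum_k\sigma_N(k)\big(|\hat\phi(k)|^2-\E|\hat\phi(k)|^2\big),\\
\Xi(\sT,\sQ)&=\det{}_3(1+\sT)\,e^{\pc((1+\sT)^{-1}\sQ)}\Omega .
\end{align*}
Here $\det_3(1+\sT)=\det(1+\sT)e^{-\tr\sT+\frac12\tr\sT^2}$, and a $u\bar u$ block is identified with its antisymmetric extension. The variable $\mathcal V$ converges in $L^2(\P)$.

Let $\mathfrak S_p$ denote the Schatten classes. A singular value decomposition gives
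\[
\|\Xi\|^2=\big|e^{-\tr\sT+\frac12\tr\sT^2}\big|^2\det\big((1+\sT)(1+\sT)^*+\sQ\sQ^*\big).
\]
Split $\sT=\sT'+\sT''$, where $\sT'$ carries the singular values above $\frac12$. Then $\|\sT'\|_{\mathfrak S_1}+\|\sT'\|^2_{\mathfrak S_2}\lesssim\|\sT\|^3_{\mathfrak S_3}$. Factor $1+\sT''$ out of the determinant on both sides. Then use $|\det_3(1+\sT'')|\le\exp(C\|\sT\|^3_{\mathfrak S_3})$ and $|\det(1+X)|\le\exp\|X\|_{\mathfrak S_1}$ to get
\[
\|\Xi(\sT,\sQ)\|^2\le\exp\big(C\|\sT\|_{\mathfrak S_3}^3+C\|\sQ\|^2_{\mathfrak S_2}\big).
\]
So $\Xi$ extends to an entire function, with a bound independent of the dimension. By Cauchy's estimate it is Lipschitz on bounded subsets of $\mathfrak S_3\times\mathfrak S_2$, uniformly in $N$.

For a Littlewood--Paley block $\Delta_\mu$, the Kato--Seiler--Simon inequality \cite[Chapter~4]{Sim} reads $\|\Delta_\mu\circ f\|_{\mathfrak S_3(L^2)}\lesssim\mu^{2/3}\|f\|_{L^3}$. It bounds the $\mathfrak S_3(H^s)$ norm of $\Delta_\mu(D^*)^{-1}\phi\Delta_{\mu'}$ by a multiple of $\mu^{s-1/3}\mu'^{-s}(\mu\vee\mu')^\kappa\|\phi\|_*$, which is summable. Also $(D^*)^{-1}\colon H^{-s}\to H^s$ belongs to $\mathfrak S_3$. Hence
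\[
\|\sT\|_{\mathfrak S_3}+\|\sQ\|_{\mathfrak S_2}\lesssim\|\phi\|_* ,
\]
and $(\sT,\sQ)$ converges in these norms. So $G_0$ converges in probability, and we may take $\Phi_0=2\mathcal V+C(1+\|\phi\|_*^3)$.

To check \eqref{eq:Phi0}, put $h=P_{2N}h_0$. The shift of $2\mathcal V$ produces the term $-\lambda\|h\|_4^4$. For $j\le3$, interpolating $h^j$ between $L^1$ and $W^{1,1}$ gives
\[
|\langle\phi^{:4-j:},h^j\rangle|\le\CX\|h\|_4^{j-1/2}\|h\|^{1/2}_{H^1}.
\]
The terms containing $\sigma_N$ and $h$ are $O((\CX+\|h\|_4)\|h\|_{H^1})$, and the cubic term is $O(\CX+\|h\|_4^3)$. Young's inequality gives \eqref{eq:Phi0}.

Finally, $\langle\Omega,G_0\rangle=e^{\mathcal V}\det_3(1+\sT)$. In a suitable basis of $\C^2$, the operator $\sn$ becomes $\left(\begin{smallmatrix}\partial_2&\partial_1\\\partial_1&-\partial_2\end{smallmatrix}\right)$. In that basis, $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)P_N(D^*+g\phi)P_N$ is real and antisymmetric, so its determinant is non-negative. Since $\tr\sT$ and $\tr\sT^2$ are real, $\det_3(1+\sT)\ge0$. Neither this determinant nor its limit vanishes when $\|\phi_0\|_*$ is small enough, and that event has positive probability.
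\end{proof}

\begin{lemma}\label{lem:inv}
For every $N$, $\langle\CO\rangle_N^{\rm eq}$ is invariant under translation of all the times.
\end{lemma}
\begin{proof}
Consider smooth functions $F$ from $E_N$ to the polynomials in the modes of $\bu$, all of whose derivatives grow at most exponentially. The pair $(\tilde\varphi,\tilde\sm)$ from the proof of Proposition~\ref{prop:zakai} is a time-homogeneous Markov process, and $\tilde\sm$ is linear in its initial value. It therefore defines a semigroup $\mathcal P_t$ on such functions. The class is preserved, by \eqref{eq:sup} and the one-sided Lipschitz bound on the drift. By It\^o's formula, $\partial_t\mathcal P_tF=(\mathcal L_B+\mathcal L_F)\mathcal P_tF$, where
\[
\mathcal L_B=\tfrac12\Delta_\phi-\nabla_\phi\mathcal S_N\cdot\nabla_\phi .
\]
Here $\mathcal S_N$ is the truncated action with the counterterms of \eqref{eq:w}. The term $-gq(\bu,\bu)\cdot\nabla_\phi$ comes from the covariation of $\tilde\varphi$ and $\tilde\sm$. The operator $\mathcal L_F$ generates the linear fermionic dynamic with $\phi$ frozen.

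The initial state is proportional to the Lebesgue--Berezin integral against $e^{-2\mathcal S_N}$, a weight which decays like $e^{-c\|\phi\|^4}$. Integration by parts in $\phi$ shows that it annihilates $\mathcal L_BF$. For $\mathcal L_F$, put $D_\phi=P_N(D^*+g\phi)P_N$. The frozen dynamic preserves Gaussian functionals, and moves their $u\bar u$ covariance according to
\[
\dot C=-DD_\phi C-CD_\phi D+D\mathcal QD .
\]
Since $D\mathcal QD=D$, the covariance $C=\frac12D_\phi^{-1}$ of the weight $e^{-2\int\bar u\cdot D_\phi u}$ is stationary. So the Berezin integral annihilates $\mathcal L_FF$ whenever $D_\phi$ is invertible, and by continuity for all $\phi$.

The initial state is therefore invariant under $\mathcal P_t$. By the Markov property, a correlation function with earliest time $t$ is the initial expectation of $\mathcal P_tF$, for an $F$ that depends only on the time differences.
\end{proof}

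\begin{proof}[Proof of Theorem~\ref{thm:3}]
Multiply the numerator and the denominator in \eqref{eq:w} by the constant of Lemma~\ref{lem:init}. Both then converge, by Theorem~\ref{thm:conv}. The denominator equals $\E\langle\Omega,G_0\rangle$, and its limit is positive by Lemma~\ref{lem:init} and Fatou's lemma. The invariance in Lemma~\ref{lem:inv} passes to the limit.
\end{proof}

\end{document}
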